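\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{pr}[subsection]{Proposition}
\newtheorem{lm}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{df}[subsection]{Definition}
\numberwithin{equation}{subsection}

\def\Z{\mathbf Z}
\def\C{\mathbf C}
\def\P{\mathbf P}
\def\A{\mathbf A}
\def\cP{\mathcal P}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\disc{{\rm disc}}
\def\Jac{{\rm Jac}}

\begin{document}

\title{Polynomials in several variables with given discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a ring of $S$-integers, there are up to translation only finitely many polynomials in $n$ variables with a given nonsingular leading form and a given non-zero discriminant. This proves the Shafarevich conjecture for hypersurfaces with a prescribed smooth hyperplane section, in every dimension and degree. We deduce it from a higher-dimensional form of Siegel's theorem, whose hypothesis concerns the monodromy at infinity.
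\end{abstract}

\maketitle

Let $K$ be a number field, $S$ a finite set of places of $K$ containing the infinite ones, and $R=\cO_{K,S}$ the ring of $S$-integers. For a polynomial $F(x_1,\ldots,x_n)$ of degree $d\geqslant2$, we write $\disc(F)$ for the divided discriminant \cite[\S2]{Sa} of its homogenization. If $F$ has coefficients in $R$, then $\disc(F)$ is a unit exactly when $F$ defines a hypersurface of $\P^n_R$ which is smooth over $R$.

Call a form \emph{nonsingular} if the origin is its only critical point over $\bar K$. Our main result is the following. It is proved, for arbitrary weights of the variables, as Theorem \ref{main}.

\smallskip
\noindent{\bf Theorem}. {\it Let $f\in R[x_1,\ldots,x_n]$ be a nonsingular form of degree $d\geqslant2$, and let $D\in K^\times$. The polynomials $F\in R[x_1,\ldots,x_n]$ with leading form $f$ and $\disc(F)=D$ fall into finitely many classes under the translations $F(x)\mapsto F(x+a)$, $a\in R^n$.}

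\smallskip
\noindent[Geometrically: up to linear isomorphism, only finitely many smooth hypersurfaces of $\P^n_R$ cut out a given smooth hypersurface on a given hyperplane.]
\smallskip

For $n=1$ this is the finiteness theorem of Birch--Merriman \cite{BM} and Gy\H ory \cite{Gy}; see \cite{EG}. For larger $n$, it belongs to the Shafarevich conjecture for hypersurfaces \cite[Conjecture 1.4]{JL}, which predicts that $\P^n_R$ contains only finitely many smooth hypersurfaces of degree $d$ up to linear isomorphism. That conjecture is known for plane curves by Faltings \cite{Fa1}, and in some cases of small degree; see \cite{JL}, \cite{JLM}. Lawrence and Venkatesh \cite{LV} showed that the hypersurfaces smooth over $\Z[1/N]$ are not Zariski dense, when $n$ is large and $d$ is large in terms of $n$. Their sparsity is studied in \cite{ELV}, and their existence over $\Z$ in \cite{Ch}. Finiteness theorems for subvarieties of abelian varieties are proved in \cite{LS} and \cite{KM}.

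The Theorem gives finiteness, with no exceptional set, in three further situations (\S\ref{sex}):
\begin{itemize}
\item hypersurfaces of any dimension and degree with a transversal flag over $R$;
\item surfaces of any degree in $\P^3$ with a plane section smooth over $R$;
\item an infinite series of families of weighted hypersurfaces in every dimension, with no auxiliary datum.
\end{itemize}
We do not prove the conjecture in $\P^n$ without a hyperplane section, and our results are not effective.

Our starting point is Saito's theorem \cite{Sa}, which identifies the double covering $\sqrt{\pm\disc}$ of the space of smooth hypersurfaces with the determinant of their cohomology, by examining the monodromy around the discriminant. We use whole towers of coverings given by cohomology, and examine the monodromy around every divisor at infinity of every subvariety. In \S\ref{sint} we show that the integral points of a smooth affine variety are not dense if each loop at infinity has infinitely many conjugates in the profinite fundamental group. In \S\ref{sper} we show that a loop has this property as soon as the critical values of $F$ take different orders of magnitude along it. The discriminant is the product of the critical values (\S\ref{sdisc}), so this is what happens when $F$ goes to infinity with fixed discriminant.

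The idea of splitting the boundary in an \'etale covering and then applying the subspace theorem is due to Corvaja and Zannier \cite{CZ} for curves. Faltings \cite{Fa2} split the branch curves of certain projections in a similar way. Coverings of projective varieties are used for related purposes in \cite{AM} and \cite{GP}. Our Diophantine input is the inequality of Ru and Vojta \cite{RV}. The periods of \S\ref{sper} are analogues in several variables of those of Deligne and Mostow \cite{DM}. Cyclic coverings were applied to discriminant complements by Carlson and Toledo \cite{CT}, and twisting by a variable character is also central to \cite{LS}.

\section{Integral points and loops at infinity}\label{sint}

\subsection{}
We fix an embedding $\bar K\subset\C$. Let $Y$ be a separated $K$-scheme of finite type. We call a subset of $Y(K)$ \emph{integral} if it lies in $\mathcal Y(\cO_{K,S})$ for some $S$ and some model $\mathcal Y$ of finite type over $\cO_{K,S}$. Integrality is preserved by finite extensions of $K$, by images under morphisms, and by inverse images under proper morphisms. By the Chevalley--Weil theorem, the points of a finite \'etale covering that lie over an integral set are all rational over one number field.

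Until Theorem \ref{siegel} inclusive, $\bar Y$ is a smooth projective geometrically connected variety of dimension $r\geqslant1$, and $Y\subset\bar Y$ is the complement of a divisor with simple normal crossings. We enlarge $K$ so that the boundary components are geometrically irreducible.

We write $h_B$ for a height and $m_S(B,\cdot)$ for a proximity function of a divisor $B$. If $B$ is supported on the boundary, then
\begin{equation}\label{hm}
h_B=m_S(B,\cdot)+O(1)
\end{equation}
on any given integral subset of $Y(K)$, for $S$ large enough. The same holds for Cartier divisors on the boundary of any projective compactification.

\begin{df}
A boundary component $B$ is \emph{splitting} if a small loop around $B$ has infinitely many conjugates in the profinite completion $\hat\pi_1(Y(\C))$.
\end{df}

\subsection{}
We recall the General Theorem of Ru and Vojta \cite{RV} in the case that we need. Let $X$ be a projective variety over a number field, and $L$ an ample line bundle. For a non-zero effective Cartier divisor $E$, put
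$$\beta(L,E)=\liminf_{N\to\infty}\frac{\sum_{k\geqslant1}h^0(L^N(-kE))}{N\,h^0(L^N)}.$$
If $E_1,\ldots,E_c$ are pairwise disjoint and $\beta(L,E_i)\geqslant\beta>0$ for all $i$, then
\begin{equation}\label{RV}
\beta\sum_i m_S(E_i,x)\leqslant 2h_L(x)+O(1)
\end{equation}
for all rational points $x$ outside a proper closed subset.

\begin{pr}\label{small}
Let $B$ be a splitting component, $A$ an ample divisor on $\bar Y$, $\Sigma\subset Y(K)$ an integral set, and $\varepsilon>0$. Then $h_B\leqslant\varepsilon h_A+O(1)$ on $\Sigma$, outside a proper closed subset of $Y$.
\end{pr}

\begin{proof}
We may assume that $A$ and $A+B$ are very ample. Take a connected \'etale Galois covering of $Y_{\bar K}$ with finite group $G$, and let $\pi\colon X\to\bar Y_{\bar K}$ be the normalization in it.

Locally for the complex topology, $X$ is the quotient of a Kummer covering of a polydisc by a finite diagonal group. Hence $X$ is Cohen--Macaulay, $\pi$ is flat, and $\pi^{-1}(B)$ is locally irreducible. Thus
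$$\pi^*B=E_1+\cdots+E_c,$$
where the $E_i$ are pairwise disjoint effective Cartier divisors with irreducible supports. They are permuted transitively by $G$, so each is finite flat of degree $|G|/c$ over $B$.

The stabilizer of $E_1$ is a decomposition group. It is the image of the fundamental group of a punctured tubular neighbourhood of the open part of $B$, and the loop around $B$ is central in that fundamental group. Therefore $c$ is at least the number of conjugates of the image of this loop in $G$. Since $B$ is splitting, we can make $c$ as large as we like.

Put $L=\pi^*\cO(A)$ and fix an integer $T\geqslant1$. On $E_i$ we have $\cO(-E_i)=\pi^*\cO(-B)$. Choose sections of $\cO(A+B)$ and of $\cO(A)$ which do not vanish identically on $B$. By flatness, their pull-backs are not zero divisors on $E_i$. Multiplying by their powers, we obtain injections
$$L^N(-kE_i)|_{E_i}\hookrightarrow L^{N+k}|_{E_i}\hookrightarrow L^{(T+1)N}|_{E_i}\qquad(0\leqslant k\leqslant TN).$$
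It follows that
$$h^0(L^N(-TNE_i))\geqslant h^0(L^N)-TN\cdot h^0\bigl(E_i,L^{(T+1)N}\bigr).$$
By the asymptotic Riemann--Roch theorem, the right hand side divided by $h^0(L^N)$ tends to
$$1-\frac{rT(T+1)^{r-1}}{c}\cdot\frac{(A^{r-1}\cdot B)}{(A^r)}.$$
We choose the covering so that this number exceeds $\frac12$. Then $\beta(L,E_i)\geqslant T/2$ for every $i$.

After enlarging $K$ and $S$, the variety $X$ and the divisors $E_i$ are defined over $K$, and $\Sigma$ lifts to an integral subset of $\pi^{-1}(Y)(K)$. Now (\ref{hm}) and (\ref{RV}) give $\frac T2h_B\leqslant2h_A+O(1)$ on $\Sigma$, outside a proper closed subset. It suffices to take $T\geqslant4/\varepsilon$.
\end{proof}

\begin{thm}\label{siegel}
Let $g=(g_1,\ldots,g_m)\colon Y\to\A^m$ be a morphism which is generically finite onto its image. Assume that every boundary component along which some $g_j$ has a pole is splitting. Then no integral subset of $Y(K)$ is Zariski dense.
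\end{thm}

\begin{proof}
Let $E$ be the sum of the components along which some $g_j$ has a pole. The functions $1,g_1,\ldots,g_m$ are sections of a multiple of $E$, so $E$ is big. If $A$ is ample, then $eE-A$ is linearly equivalent to an effective divisor for some $e>0$. Hence $h_A\leqslant eh_E+O(1)$ outside a proper closed subset.

On an integral set $\Sigma$, Proposition \ref{small} gives $eh_E\leqslant\frac12h_A+O(1)$ outside another proper closed subset. So $h_A$ is bounded on the remaining points of $\Sigma$, and these are finite in number by Northcott's theorem.
\end{proof}

The following consequence is not needed later. Note that the variation in it is not assumed to come from geometry.

\begin{cor}
Let $M$ be a smooth affine variety over $K$, with a polarized variation of $\Z$-Hodge structure on $M(\C)$. Assume that the monodromy has infinite order along every holomorphic map from a punctured disc to $M(\C)$ with a pole at the origin. Then every integral subset of $M(K)$ is finite.
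\end{cor}

\begin{proof}
Otherwise, let $Y$ be a projective resolution of a component of positive dimension of the closure of such a set. It contains a dense integral set. The map $Y\to M$ is proper, so the monodromy $\gamma$ around each boundary component of $Y$ has infinite order. It is quasi-unipotent \cite[Lemma 4.5]{Sch}, and hence is not semisimple.

A subgroup of finite index of the monodromy group of $Y$ acts semisimply \cite[Theorem 7.25]{Sch}, so $\gamma$ is not central in any such subgroup. Thus $\gamma$ has infinitely many conjugates. A finitely generated linear group is residually finite (Malcev), so these conjugates remain distinct in the profinite completion. All boundary components are therefore splitting, contrary to Theorem \ref{siegel}.
\end{proof}

\section{Discriminant and critical values}\label{sdisc}

\subsection{}\label{setup}
We give the variables $x_1,\ldots,x_n$ positive integral weights $w_1,\ldots,w_n$ with greatest common divisor $1$. We fix a nonsingular weighted homogeneous polynomial $f\in K[x]$ of weight $d\geqslant2\max w_i$. Let $\cP$ be the affine space of the polynomials
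$$F=f+(\text{terms of weight}<d).$$

Two groups act on $\cP$. The first is the unipotent group $\cU$ of substitutions $x_i\mapsto x_i+g_i(x)$, where all the terms of $g_i$ have weight $<w_i$. If all $w_i=1$, this is the group of translations. The second is the multiplicative group, acting by
$$(s\cdot F)(x)=s^dF(s^{-w_1}x_1,\ldots,s^{-w_n}x_n).$$
This action has positive weights, and it extends to $s=0$ by $0\cdot F=f$.

Choose monomials $e_1,\ldots,e_\mu$ forming a basis of the algebra $\Jac(f)=K[x]/(\partial_1f,\ldots,\partial_nf)$. The leading forms $\partial_if$ of the $\partial_iF$ form a regular sequence. Hence, for $F\in\cP$ with coefficients in any $K$-algebra, $\Jac(F)$ is free with the same basis. We put
\begin{align*}
\Delta(F)&=\det\bigl(F:\Jac(F)\bigr),\\
C(F;z)&=\det\bigl(z-F:\Jac(F)\bigr)=z^\mu+C_1(F)z^{\mu-1}+\cdots+C_\mu(F).
\end{align*}
The roots of $C(F;z)$ are the critical values of $F$, and $\Delta(F)$ is their product, with multiplicities. The $C_j$ are $\cU$-invariant polynomials on $\cP$, and $C_j(s\cdot F)=s^{jd}C_j(F)$. The open subset $\cP^\circ=\{\Delta\ne0\}$ consists of the $F$ for which the hypersurface $F=0$ of $\A^n$ is smooth.

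\begin{lm}\label{compare}
If all $w_i=1$, then $\disc=c_f\Delta$ on $\cP$ for a constant $c_f\in K^\times$.
\end{lm}

\begin{proof}
As $f$ is nonsingular, the projective closure of $F=0$ is smooth at infinity. So $\disc$ and $\Delta$ have the same zeros. The polynomial $\Delta$ is monic in the constant term of $F$, and a general $F$ has $\mu$ distinct critical values. Hence $\Delta$ is squarefree, and it divides $\disc$. Both polynomials have weight $d(d-1)^n$ for the action of $s$. For $\Delta$, this is because $\mu=(d-1)^n$. For $\disc$, it is the transformation rule \cite[(2.2.4)]{Sa} applied to the homogenizing variable.
\end{proof}

\subsection{}
Let $\cV\subset\cP$ be the subspace of the polynomials $f+\sum t_je_j$, where the sum is over the $e_j$ of weight $<d$. It is stable under the multiplicative group.

\begin{lm}\label{normal}
There is a morphism $u\colon\cP\to\cU$ over $K$ such that $\nu(F)=F\circ u(F)$ lies in $\cV$ for every $F\in\cP$.
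\end{lm}

\begin{proof}
We treat the weights $e=d-1,d-2,\ldots,0$ in turn. The part of weight $e$ of $F$ is the sum of a combination of the $e_j$ and of an expression $\sum g_i\partial_if$. Here $g_i$ has weight $w_i-(d-e)$, and may be chosen to depend linearly on that part. The substitution $x_i\mapsto x_i-g_i$ removes $\sum g_i\partial_if$ and leaves the terms of weight $>e$ unchanged. We take for $u(F)$ the composite of these substitutions.
\end{proof}

\begin{pr}\label{finite}
The morphism $(C_1,\ldots,C_\mu)\colon\cV\to\A^\mu$ is finite.
\end{pr}

\begin{proof}
We use two known results on the small members of the miniversal deformation $f+\sum_{j=1}^\mu t_je_j$ over $\C$.

(a) If all the critical points near the origin have the same critical value, then there is only one such point, and so it has Milnor number $\mu$. This is the non-splitting theorem of Gabrielov, Lazzeri and L\^e; see \cite{Ga}, \cite{Le}.

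(b) If the zero fibre has a singular point of Milnor number $\mu$ near the origin, then $t_j=0$ for all $e_j$ of weight $<d$. This is Varchenko's description of the $\mu$-constant stratum \cite{Va}.

The morphism is homogeneous for positive weights. So it suffices to show that a polynomial $F\in\cV(\C)$ whose only critical value is $0$ equals $f$. The polynomials $s\cdot F$ have the same property, and they tend to $f$ as $s\to0$. By (a) and (b), we have $s\cdot F=f$ for small $s\ne0$. Hence $F=f$.
\end{proof}

\section{Periods}\label{sper}

In this section we work over $\C$, and we prove the following.

\begin{thm}\label{loop}
Let $Y$ be a smooth connected quasi-projective variety with a morphism to $\cP^\circ$. Let $\varphi$ be a holomorphic map from a punctured disc to $Y$, such that the corresponding family $F_t\in\cP^\circ$ is meromorphic at $t=0$. Assume that the critical values of $F_t$, as Puiseux series in $t$, do not all have the same order. Then the loop defined by $\varphi$ has infinitely many conjugates in $\hat\pi_1(Y)$.
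\end{thm}

Adding the square of a new variable does not change the critical values. We may therefore assume $n\geqslant2$, after doubling $d$ and the old weights if $d$ is odd. We put
$$\alpha=\frac{w_1+\cdots+w_n}d,\qquad dx=dx_1\wedge\cdots\wedge dx_n.$$

\subsection{\it The fibres of $F$}\label{fibres}
For $F\in\cP$ and $z\in\C$, let $Z(F,z)\subset\C^n$ be the fibre $F=z$. Since $f$ is nonsingular, the closure of $Z(F,z)$ in the orbifold $\P(1,w_1,\ldots,w_n)$ is smooth along the hyperplane at infinity and transversal to it. Hence, away from the critical points of $F$, vector fields on the $(F,z)$-space lift to the family of these closures, tangentially to the divisor at infinity. The families considered below are then locally trivial by Ehresmann's argument. In particular, this applies to the family $Z(F,z)$ over the set $C(F;z)\ne0$.

For fixed $F$ and a flat family of classes $\delta\in H_{n-1}(Z(F,z),\C)$, we put
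$$\Phi_\delta(z)=\int_\delta\frac{dx}{dF}.$$
This is a multivalued holomorphic function on the complement of the critical values.

\begin{lm}\label{expand}
Let $F\in\cP^\circ$. Let $r_0$ and $r_\infty$ be the smallest and the largest absolute value of its critical values.

{\rm1.} Over each of the regions $0<|z|<r_0$ and $|z|>r_\infty$, the monodromy $h$ of $H_*(Z(F,z),\C)$ satisfies $h^d=1$, and there are convergent expansions
$$\Phi_\delta(z)=\sum_\beta\phi_\beta z^{\beta-1}.$$
Here $\beta$ runs through $1,2,\ldots$ in the first region, and through $\alpha,\alpha-\frac1d,\alpha-\frac2d,\ldots$ in the second.

{\rm2.} At every critical point of $F$ there is a vanishing cycle $\delta$ for which $\Phi_\delta$ is not identically zero.
\end{lm}

\begin{proof}
1. The first region is clear, since the disc $|z|<r_0$ contains no critical value. In the second region we put $s=z^{-1/d}$. The map $(x_i)\mapsto(s^{w_i}x_i)$ identifies $Z(F,z)$ with $Z(s\cdot F,1)$, and $dx/dF$ with $z^{\alpha-1}dx/d(s\cdot F)$. The number $1$ is not a critical value of $s\cdot F$ for any $s$ in the disc $|s|<r_\infty^{-1/d}$, including $s=0$. The assertion follows.

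2. By the theorem of Brieskorn and Sebastiani, a germ of $n$-form at an isolated critical point whose periods over all vanishing cycles are identically zero lies in $dF\wedge d\Omega^{n-2}$; see \cite{Ma}. Such a form vanishes at the critical point, and $dx$ does not.
\end{proof}

\subsection{\it Irreducibility}
For $F\in\cP^\circ$, let $X_F\subset\C^n$ be the complement of $Z(F,0)$. For $\kappa\in\C$, let $\cL_\kappa$ be the local system of rank one on $X_F$ spanned by the branches of $F^{-\kappa}$. For a flat family of classes $\sigma\in H_n(X_F,\cL_\kappa)$, we call
$$J_\sigma(F)=\int_\sigma F^{-\kappa}dx$$
a \emph{$\kappa$-period}. It is a multivalued holomorphic function on $\cP^\circ$.

We take $\kappa$ in the open interval
$$\mathcal I=\Bigl(\alpha,\ \alpha+\frac1d\Bigr).$$
Since $d\alpha$ is an integer, we then have $d\kappa\notin\Z$. We call $\kappa\in\mathcal I$ \emph{admissible} if it is a rational number whose denominator is a prime not dividing $d$. There are infinitely many admissible numbers.

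\begin{pr}\label{irr}
Let $\kappa$ be admissible. There are a local system $\mathbb H$ on $\cP^\circ$ and a holomorphic section $\eta$ of $\mathbb H\otimes\cO$ with the following properties.

{\rm1.} Every $\kappa$-period is locally of the form $\langle\tau,\eta\rangle$, for a flat section $\tau$ of the dual of $\mathbb H$.

{\rm2.} For every smooth connected quasi-projective variety $Y$ over $\cP^\circ$, the pull-back of $\eta$ lies in $\mathbb T\otimes\cO_Y$ for an irreducible local subsystem $\mathbb T\subset\mathbb H|_Y$.
\end{pr}

\begin{proof}
Write $\kappa=k-j/N$, with $N$ prime, $0<j<N$ and $k\geqslant1$. Let $\P$ be the weighted projective space with coordinates $x_0,x_1,\ldots,x_n,y$ of weights $1,Nw_1,\ldots,Nw_n,d$. It is well formed, since $N\nmid d$. For $F\in\cP^\circ$, the polynomial
$$G=x_0^{Nd}\,F\bigl(x_1/x_0^{Nw_1},\ldots,x_n/x_0^{Nw_n}\bigr)-y^N$$
has weight $Nd$. It defines a quasi-smooth hypersurface, because $f$ is nonsingular and $Z(F,0)$ is smooth.

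We apply the theorem of Griffiths and Steenbrink (\cite[\S4]{St}, \cite[\S4.3]{Do}). The space $H^{n+1}(\P\setminus\{G=0\})$ is a Tate twist of the primitive cohomology of the hypersurface, so it forms a polarizable variation of Hodge structure over $\cP^\circ$. The step ${\rm Fil}^{n+2-k}$ of its Hodge filtration is spanned by the classes of the forms $A\Omega/G^k$. Here $\Omega$ is the Euler form, and $A$ is a polynomial of weight $kNd-(1+Nd\alpha+d)$.

The $N$-th roots of unity $\zeta$ act on $\P$ by $y\mapsto\zeta y$. Let $\mathbb H$ be the eigenspace on which $\zeta^*=\zeta^j$. It is a polarizable complex variation of Hodge structure. The numerators belonging to it are the $A=y^{j-1}A'$, where $A'$ is a polynomial in $x_0,x_1,\ldots,x_n,y^N$ of weight
$$b=Nd(\kappa-\alpha)-1.$$
Since $\kappa\in\mathcal I$, we have $0\leqslant b<N$. So $A'$ is a multiple of $x_0^b$. Thus ${\rm Fil}^{n+2-k}\mathbb H$ is spanned by the class $\eta$ of a single form. On the chart $x_0=1$, this form is
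$$\frac{y^{j-1}\,dx\wedge dy}{(F-y^N)^k}.$$

1. Let $\widetilde X_F=\{(x,y): y^N=F(x)\neq0\}$. It is a cyclic \'etale covering of $X_F$, on which $y^jF^{-k}$ is a branch of $F^{-\kappa}$. So every $\kappa$-period is the integral of $y^jF^{-k}dx$ over a flat family of cycles of $\widetilde X_F$ with complex coefficients.

Let $v$ run through a small circle around $1$. The map $(x,y,v)\mapsto(x,vy)$ sends the product of such a cycle with this circle to a cycle of $\P\setminus\{G=0\}$. The pull-back of our form is
$$y^jF^{-k}dx\wedge\frac{v^{j-1}dv}{(1-v^N)^k}.$$
The residue of the last factor at $v=1$ is $\pm\frac1N\binom{j/N-1}{k-1}$, which is not zero. This proves assertion 1.

2. By Deligne's theorem \cite[Proposition 1.13]{De}, there is an isomorphism of complex variations $\mathbb H|_Y\simeq\bigoplus_i\mathbb T_i\otimes M_i$. Here the $\mathbb T_i$ are irreducible as local systems, and the $M_i$ are constant complex Hodge structures. Each $M_i$ is a direct sum of lines. Hence $\mathbb H|_Y$ is a direct sum of subvariations which are irreducible as local systems. The bundle ${\rm Fil}^{n+2-k}$ is the direct sum of its intersections with these summands. As it has rank at most one, it lies in one of them.
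\end{proof}

\subsection{\it Local monodromy}
Let $F_t\in\cP^\circ$ be a holomorphic family over a punctured disc, whose critical values $c_1(t),\ldots,c_\mu(t)$ are single-valued and meromorphic at $t=0$. We study the $\kappa$-periods of $F_t$ as multivalued functions of $t$.

\begin{pr}\label{local}
Let $a$ be either the largest or the smallest of the orders of the $c_i(t)$ at $t=0$. There is a finite set $\Lambda\subset\C^\times$ with the following property. For all but finitely many $\kappa\in\mathcal I$, some non-zero $\kappa$-period of $F_t$ is multiplied by an element of $e^{-2\pi ia\kappa}\Lambda$ when $t$ turns once around $0$.
\end{pr}

\begin{proof}
We put $g_t=t^{-a}F_t$. As $t\to0$, some critical values of $g_t$ converge in $\C^\times$. The others tend to $\infty$ if $a$ is the largest order (first case), and to $0$ if $a$ is the smallest order (second case).

Among the limits in $\C^\times$, we choose one, say $b$, of smallest absolute value in the first case, and of largest absolute value in the second. We define three subsets of $\C^\times$, with coordinate $v$:
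\begin{itemize}
\item the circle $\Gamma$ given by $|v|=\frac12|b|$ in the first case, and by $|v|=2|b|$ in the second;
\item a closed disc $Q$ with centre $b$ and radius $<\frac12|b|$, which contains no other limit;
\item the segment $I$ of the ray through $b$ that joins $\partial Q$ to a point $q\in\Gamma$.
\end{itemize}
We shrink the punctured disc. Then $Q$ contains a critical value of $g_t$, no critical value lies on $\Gamma\cup I\cup\partial Q$, and all critical values lie on the same side of $\Gamma$ as $b$. We put
$$W_t=g_t^{-1}(\Gamma\cup I\cup Q)\subset X_{F_t},\qquad M_t=H_n\bigl(g_t^{-1}(I\cup Q),\,g_t^{-1}(q);\C\bigr).$$
By \ref{fibres}, all these spaces vary locally trivially with $t$. Indeed, the vector fields can be lifted so as to preserve $g_t$ outside a small neighbourhood of the critical points. Let $\Lambda$ be the set of eigenvalues of the monodromy of $M_t$. It does not depend on $\kappa$.

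Let $\kappa\in\mathcal I$. With coefficients in $\cL_\kappa$, the monodromy of the fibration $g_t^{-1}(\Gamma)\to\Gamma$ is $e^{-2\pi i\kappa}h$, where $h^d=1$ by Lemma \ref{expand}.1. Since $d\kappa\notin\Z$, the operator $e^{-2\pi i\kappa}h-1$ is invertible. The Wang sequence therefore gives $H_*(g_t^{-1}(\Gamma),\cL_\kappa)=0$. Fix a branch of $\log v$ on $I\cup Q$. Then the branches of $F_t^{-\kappa}$ over $I\cup Q$ are the functions $t^{-a\kappa}g_t^{-\kappa}$, up to constants. By excision, we obtain an isomorphism of local systems
$$H_n(W_t,\cL_\kappa)\simeq M_t\otimes\C\,t^{-a\kappa}.$$
The monodromy on the left thus has its eigenvalues in $e^{-2\pi ia\kappa}\Lambda$. The map $\sigma\mapsto J_\sigma$ commutes with monodromy. So it remains to show that, for all but finitely many $\kappa\in\mathcal I$, this map is not zero on $H_n(W_t,\cL_\kappa)$.

We fix $t$, and write $F=F_t$ and $z_0=t^aq$. Take a critical point lying over $Q$, and a vanishing cycle as in Lemma \ref{expand}.2. We transport this cycle to $Z(F,z_0)$ along a path in $I\cup Q$ which avoids the critical values. We obtain a cycle $\delta$ with $\Phi_\delta\not\equiv0$, which bounds a compact chain $\tau$ in $g_t^{-1}(I\cup Q)$. Neither $\delta$ nor $\tau$ depends on $\kappa$.

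We fix a branch of $\log z$ on $t^a(I\cup Q)$, and use it to regard $\delta$ and $\tau$ as chains with coefficients in $\cL_\kappa$. Define $\delta'\in H_{n-1}(Z(F,z_0),\C)$ by
$$(e^{-2\pi i\kappa}h-1)\delta'=\delta.$$
We carry $\delta'$ once around $\Gamma$, and add a suitable chain in $Z(F,z_0)$, on which $dx$ vanishes. This gives a twisted chain $\tau'$ with boundary $\delta$. So $\sigma=\tau-\tau'$ is a twisted cycle of $W_t$.

With the notation of Lemma \ref{expand}.1, the series
$$\Psi_\delta(z)=\sum_\beta\frac{\phi_\beta}{\beta-\kappa}\,z^{\beta-\kappa}$$
is a primitive of $z^{-\kappa}\Phi_\delta(z)$ along the circle $t^a\Gamma$. This construction applies to any class and is linear in it. The continuation of $\Psi_{\delta'}$ around the circle is $e^{-2\pi i\kappa}\Psi_{h\delta'}$. Hence the integral of $F^{-\kappa}dx$ over $\tau'$ is $\Psi_\delta(z_0)$, and
\begin{equation}\label{mellin}
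J_\sigma(F)=\int_\tau F^{-\kappa}dx-\sum_\beta\frac{\phi_\beta}{\beta-\kappa}\,z_0^{\beta-\kappa}.
\end{equation}
The first term on the right is an entire function of $\kappa$. The second is meromorphic on $\C$, with a pole at each $\beta$ such that $\phi_\beta\ne0$. There is such a $\beta$, since $\Phi_\delta\not\equiv0$. So the right hand side of (\ref{mellin}) is a non-zero meromorphic function on $\C$. It has only finitely many zeros in the bounded interval $\mathcal I$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{loop}}]
Suppose that the loop $\gamma$ has finitely many conjugates. Its centralizer is then open in $\hat\pi_1(Y)$. We replace $Y$ by the corresponding finite \'etale covering, to which $\varphi$ lifts. Now $\gamma$ is central in $\hat\pi_1(Y)$. Finitely generated linear groups are residually finite, so the image of $\gamma$ is central in the image of every linear representation of $\pi_1(Y)$. The same holds for the powers of $\gamma$. Replacing $t$ by a power, we may therefore assume that the critical values are single-valued.

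Let $\kappa$ be admissible. By Schur's lemma, $\gamma$ acts by a scalar on the local system $\mathbb T$ of Proposition \ref{irr}. Hence all the $\kappa$-periods of $F_t$ are multiplied by one and the same number when $t$ turns around $0$.

Let $a$ and $a'$ be the largest and the smallest order of the critical values, and let $\Lambda$ and $\Lambda'$ be the corresponding sets in Proposition \ref{local}. We find that
$$e^{2\pi i(a-a')\kappa}\in\{\lambda/\lambda' : \lambda\in\Lambda,\ \lambda'\in\Lambda'\}$$
for all but finitely many admissible $\kappa$. Since $a\ne a'$, only finitely many $\kappa\in\mathcal I$ satisfy this condition. This is a contradiction.
\end{proof}

\section{Finiteness}

\begin{thm}\label{main}
Let $f\in R[x_1,\ldots,x_n]$ be a nonsingular weighted homogeneous polynomial as in {\rm\ref{setup}}, and let $D\in K^\times$.

{\rm1.} Every integral subset of $\{F\in\cV(K):\Delta(F)=D\}$ is finite.

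{\rm2.} The set $\{F\in\cP(R):\Delta(F)=D\}$ is a finite union of orbits of $\cU(R)$.

{\rm3.} The set $\{F\in\cP(R):\Delta(F)\in DR^\times\}$ is a finite union of orbits of $\cU(R)\rtimes R^\times$.
\end{thm}

By Lemma \ref{compare}, assertion 2 for $w_1=\cdots=w_n=1$ is the Theorem of the introduction.

\begin{proof}
1. Suppose that such a set is infinite. Let $Y$ be a projective resolution of a component of positive dimension of its Zariski closure in $\cV$. Then $Y$ contains a dense integral set. We choose a projective compactification $\bar Y$ whose boundary has simple normal crossings. By Proposition \ref{finite}, the morphism $(C_1,\ldots,C_\mu)\colon Y\to\A^\mu$ is generically finite onto its image.

Let $B$ be a boundary component along which some $C_j$ has a pole. A small disc transversal to $B$ at a general point gives a family $F_t$ for which $C_j(F_t)$ has a pole at $t=0$. So some critical value of $F_t$ has negative order. The product of the critical values is the non-zero constant $D$, so the sum of their orders is zero. Hence the orders are not all equal, and $B$ is splitting by Theorem \ref{loop}. This contradicts Theorem \ref{siegel}.

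2. Let $\Sigma$ be the set in question. In the notation of Lemma \ref{normal}, $\nu(\Sigma)$ is an integral subset of $\cV(K)$ on which $\Delta=D$. It is finite by assertion 1.

We have $F=\nu(F)\circ u(F)^{-1}$. The coordinates of $u(F)^{-1}$ are fixed polynomials in the coefficients of $F$. So, for $F\in\Sigma$, these elements lie in a compact subset of the group of points of $\cU$ over the adeles outside $S$. This subset meets only finitely many cosets of the open subgroup $\prod_{v\notin S}\cU(\cO_v)$. Hence the $u(F)^{-1}$ lie in finitely many cosets $g\,\cU(R)$, and the assertion follows.

3. We have $\Delta(s\cdot F)=s^{\mu d}\Delta(F)$, and the group $R^\times/(R^\times)^{\mu d}$ is finite. So this follows from assertion 2.
\end{proof}

\section{Examples}\label{sex}

\subsection{Hyperplane sections}\label{exhyp}
Let $f\in R[x_1,\ldots,x_n]$ be a nonsingular form of degree $d\geqslant2$. Consider the forms $G\in R[x_0,\ldots,x_n]$ of degree $d$ with unit discriminant and with $G(0,x_1,\ldots,x_n)=f$. By Theorem \ref{main}.3 and Lemma \ref{compare}, {\it they fall into finitely many classes under the substitutions}
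$$x_0\mapsto sx_0,\qquad x_i\mapsto x_i+a_ix_0\qquad(s\in R^\times,\ a_i\in R).$$
This is the geometric statement given in the introduction.

\subsection{Flags}
Let $G\in R[x_1,\ldots,x_m]$ be a form of degree $d\geqslant2$. We define its \emph{principal discriminants} to be the divided discriminants of the forms $G(x_1,\ldots,x_k,0,\ldots,0)$ in $k$ variables, for $1\leqslant k\leqslant m$. For $k=1$, this means the coefficient of $x_1^d$. They are all units exactly when the hypersurface $G=0$ is smooth and transversal to the coordinate flag over $R$.

{\it The forms of degree $d$ in $m$ variables whose principal discriminants are units fall into finitely many orbits of the triangular subgroup of ${\rm GL}_m(R)$.}

For $m=1$, this is the finiteness of $R^\times/(R^\times)^d$. For $m>1$, by induction we may assume that $G(x_1,\ldots,x_{m-1},0)$ belongs to a fixed finite set. We then apply \ref{exhyp}, with $x_m$ in place of $x_0$.

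\subsection{Surfaces}
Suppose that the Shafarevich conjecture holds for hypersurfaces of degree $d$ in $\P^{n-1}_R$, and that $R$ is principal, as we may arrange by enlarging $S$. Then the forms of degree $d$ in $n$ variables with unit discriminant fall into finitely many orbits of ${\rm GL}_n(R)$. By \ref{exhyp}, there are then, up to linear isomorphism, only finitely many pairs $(X,H)$ in $\P^n_R$, where $X$ is a hypersurface of degree $d$, $H$ is a hyperplane, and both $X$ and $X\cap H$ are smooth over $R$.

The hypothesis holds for plane curves, by \cite{Fa1} (see \cite[\S1.1]{JLM}). Thus, {\it in every degree, only finitely many smooth surfaces in $\P^3_R$, up to linear isomorphism, have a plane section which is smooth over $R$.} In the same way, the cases of sextic surfaces and quartic threefolds recalled in \cite[\S1.1]{JLM} give the corresponding statement for sextic threefolds and quartic fourfolds.

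\subsection{Weighted hypersurfaces}
Let $p_1,\ldots,p_n\geqslant2$ be pairwise coprime integers, with $n\geqslant2$. We put $d=p_1\cdots p_n$ and $w_i=d/p_i$, and assume that $d\in R^\times$. Give $x_0$ the weight $1$. We call a weighted homogeneous polynomial $G\in R[x_0,\ldots,x_n]$ of weight $d$ \emph{quasi-smooth} if, in every geometric fibre over $R$, the origin is the only common zero of $G$ and its partial derivatives. In this case no auxiliary datum is needed:

{\it There are only finitely many quasi-smooth $G$, up to graded automorphisms of $R[x_0,\ldots,x_n]$. Thus the Shafarevich conjecture holds for hypersurfaces of degree $d$ in $\P(1,w_1,\ldots,w_n)$.}

Indeed, by coprimality, the only monomials of weight $d$ in $x_1,\ldots,x_n$ are the $x_i^{p_i}$. So $f=G(0,x)$ has the form $\sum a_ix_i^{p_i}$. No monomial $x_0x_i^k$ with $i\geqslant1$ has weight $d$, since $w_i>1$ divides $d$. If $a_i$ vanished in some fibre, then $G$ would be singular along the $x_i$-axis in that fibre. Hence the $a_i$ are units, and after rescaling the $x_i$ there are only finitely many possibilities for $f$.

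For $F=G(1,x)$, the algebra $R[x]/(\partial_1F,\ldots,\partial_nF)$ is finite over $R$, because the leading form of $\partial_iF$ is a unit times $x_i^{p_i-1}$. By quasi-smoothness, $F$ is invertible in this algebra. So $\Delta(F)\in R^\times$, and Theorem \ref{main}.3 applies.

For $(p_i)=(2,3)$ we recover Shafarevich's theorem on Weierstrass equations. For $(2,3,7)$ the hypersurfaces are K3 surfaces with rational double points, and for $(2,3,7,43)$ they are Calabi--Yau threefolds with quotient singularities. The canonical class is ample whenever $\frac1d+\sum\frac1{p_i}<1$.

\end{document}
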